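\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\H}{\mathbf{H}}
\newcommand{\N}[1]{\lVert#1\rVert}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title{Existence and non-compactness for the CR Yamabe problem without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every closed, strictly pseudoconvex, non-integrable almost CR manifold of positive Yamabe class, the CR Yamabe equation has infinitely many solutions, and that they form a non-compact set. As a corollary, the CR Yamabe problem is solvable for every almost CR structure compatible with a contact structure. We also prove that on a closed CR manifold of any dimension the critical equation is solvable for every coercive potential, and that compactness fails as soon as the potential exceeds the Webster curvature at one point. The proof is a min-max argument with a large number of bubbles.
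\end{abstract}

\section{Introduction}

On a closed Riemannian manifold which is not conformal to the sphere, the normalized solutions of the Yamabe equation form a compact set up to dimension $24$ \cite{KMS}. In higher dimension this fails for some specially constructed metrics \cite{Br,BM}.

The CR Yamabe problem was solved by Jerison and Lee \cite{JL1,JL2,JL3}, Gamara \cite{G}, and Gamara and Yacoub \cite{GY}. Its compactness theory is more recent. Afeltra \cite{A} proved compactness in dimension three when the p-mass is everywhere positive, and the analogous result in dimension five is in \cite{AHP}. Ahmedou, Tang, Wang and Zhang \cite{ATWZ} proved compactness in all dimensions $2n+1\ge5$ under non-vanishing conditions on the Chern tensor and its derivatives, and constructed counterexamples for $n\ge35$. Dimension three is exceptional: the mass can be negative \cite{CMY}, and solutions can blow up \cite{AP}.

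Three is also the only dimension in which the integrability condition is empty. In this paper we drop that condition in all dimensions. By an \emph{almost CR manifold} we mean a manifold $M^{2n+1}$ with a contact distribution $H=\ker\theta$ and a complex structure $J$ on $H$ such that $d\theta(\cdot,J\cdot)$ is symmetric and positive definite. These are also called strictly pseudoconvex partially integrable CR manifolds or, once $\theta$ is fixed, contact Riemannian manifolds. They are the parabolic geometries modelled on the CR sphere \cite{CS}, and they exist on every cooriented contact manifold. The structure is CR if and only if its Nijenhuis tensor $N$ vanishes. Throughout, $M$ is closed and connected and all data are smooth.

The Webster curvature $R$ is defined as in the integrable case and has the same transformation law. So does
$$R^\tau=R-\tau|N|^2,\qquad\tau\in\R.$$
The case $\tau=1$ is the scalar curvature of Tanno \cite{T} (Remark \ref{Tanno}). The form $u^{2/n}\theta$ has $R^\tau\equiv1$ if and only if $u$ solves
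\begin{equation}\label{Eq}
L_hu:=-b\Delta_bu+hu=u^{1+\frac2n},\qquad u>0,\qquad b=2+\tfrac2n,
\end{equation}
with $h=R^\tau$. We say that the Yamabe class of $R^\tau$ is positive when $L_{R^\tau}$ is coercive.

Our main result is that in positive Yamabe class compactness forces integrability.

\begin{theorem}\label{Main}
Let $M^{2n+1}$ be an almost CR manifold which is not integrable. Let $\tau<1+\frac1{3n}$, for instance $\tau=0$ or $\tau=1$, and suppose that the Yamabe class of $R^\tau$ is positive. Then there is a sequence of contact forms $u_k^{2/n}\theta$ with $R^\tau\equiv1$ and pairwise different volumes, such that $\max_Mu_k\to\infty$.
\end{theorem}

For $n\ge2$, non-integrable structures are open and dense among those compatible with $H$. Hence in every dimension $2n+1\ge5$ non-compactness is the generic behaviour in positive Yamabe class. It occurs for real-analytic structures, and arbitrarily close to any CR structure of positive Yamabe class.

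\begin{corollary}\label{Existence}
Every almost CR manifold has a contact form of constant Webster curvature. The same holds for $R^\tau$ whenever $\tau\ne1+\frac1{3n}$, and in particular for Tanno's scalar curvature.
\end{corollary}

Theorem \ref{Main} is a special case of a result for arbitrary potentials. Set
\begin{equation}\label{Threshold}
h_*=R-\frac{3n+1}{3n}|N|^2 .
\end{equation}

\begin{theorem}\label{General}
Let $M^{2n+1}$ be an almost CR manifold, $n\ge1$, and let $h\in C^\infty(M)$ be such that $L_h$ is coercive. If $h>h_*$ at some point, then \eqref{Eq} has a sequence of smooth solutions $u_k$, with pairwise different $L^{2+2/n}$ norms, such that $\max_Mu_k\to\infty$.
\end{theorem}

\begin{corollary}\label{Potentials}
On a closed strictly pseudoconvex CR manifold, \eqref{Eq} has a solution if and only if $L_h$ is coercive. If moreover $h>R$ at some point, then the set of solutions is infinite and unbounded in $L^\infty$.
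\end{corollary}

Thus the compactness theorems of \cite{A,AHP,ATWZ} are sharp with respect to the potential. They fail, on every manifold to which they apply, when any nonnegative function $\not\equiv0$ is added to $R$.

The first part of Corollary \ref{Potentials} answers the CR version of a question of Bahri and Brezis. They treated the Riemannian problem in dimensions $3$, $4$, $5$, and in higher dimension under topological assumptions \cite{BB}; for recent work on it see Chen and Ma \cite{CM}. Infinitely many solutions above the geometric potential, with bubbles along a circle, were first constructed in symmetric Riemannian situations \cite{CWY,VW}. Multiplicity results of the same kind without symmetry have recently appeared for the nonlinear Schr\"odinger equation \cite{X1} and, by a minimax principle, for the critical Neumann problem \cite{X2}.

The proof has a geometric and a topological part. We first show that Aubin's inequality is \emph{reversed} where $h>h_*$: a concentrated bubble has energy strictly larger than the energy $E$ of the flat one. For the Webster curvature this happens wherever $N\neq0$. So $k$ concentrated bubbles must cross an energy barrier before their interaction brings the energy below $kE$. If their centres lie on a curve, the height of the barrier tends to zero as $k\to\infty$. A Borsuk--Ulam argument shows that the barrier cannot be avoided. This gives Palais--Smale sequences at levels slightly above $kE$, and these cannot consist of bubbles alone. The use of many bubbles goes back to Bahri and Coron \cite{BC}, and the use of low-dimensional cycles to \cite{BB}. The Borsuk--Ulam argument on a binary tree is the one behind Gromov's waist theorem \cite{Gr,Me}.

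\begin{remark}
Wu and Wang \cite{WW} state that, for Tanno's connection, the Yamabe constant of a non-integrable structure is less than that of the sphere, and they deduce the existence of a minimizer. Their argument rests on an expansion in which $|N|^2$ has a negative coefficient. Proposition \ref{Expansion} gives the opposite sign, both for $\tau=0$ and for $\tau=1$. The coefficient in \cite{WW} depends on $n$ as ours does for $\tau=2$. We make no use of \cite{WW}, and because of this disagreement we give our computation in full.

We do not know whether the volumes in Theorem \ref{Main} are unbounded, and we do not treat the case $h\equiv h_*$ on non-integrable manifolds.
\end{remark}

\section{A review of almost CR geometry}

We follow \cite[Section 1]{M2}. Repeated Greek indices are summed from $1$ to $n$. Let $T$ be the Reeb field. Let $\theta^\alpha$ be local $(1,0)$-forms with $\theta^\alpha(T)=0$ and $d\theta=i\theta^\alpha\wedge\theta^{\bar\alpha}$, and let $e_\alpha$ be the dual frame. The Tanaka--Webster connection is given by the skew-Hermitian matrix of $1$-forms ${\omega_\beta}^\alpha$ such that
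\begin{equation}\label{Structure}
d\theta^\alpha=\theta^\beta\wedge{\omega_\beta}^\alpha+{A_{\bar\beta}}^\alpha\,\theta\wedge\theta^{\bar\beta}-\tfrac12{N_{\bar\beta\bar\gamma}}^\alpha\,\theta^{\bar\beta}\wedge\theta^{\bar\gamma},
\end{equation}
with $N$ skew in its lower indices. We set
$$\omega={\omega_\alpha}^\alpha,\qquad R=d\omega(e_\beta,\bar e_\beta),\qquad|N|^2=\sum_{\alpha,\beta,\gamma}|{N_{\bar\beta\bar\gamma}}^\alpha|^2 .$$
Integrals are taken with respect to $\theta\wedge(d\theta)^n$. For real $u$ we put $|\nabla u|^2=2\sum|e_\alpha u|^2$, and $-\Delta_b$ is the operator of the form $\int|\nabla u|^2$.

The Webster curvature of $u^{2/n}\theta$ is $u^{-1-2/n}L_Ru$ \cite[Section 3]{M1}. Under the same change $|N|^2$ is multiplied by $u^{-2/n}$, so the same law holds for $R^\tau$.

We write $\dist$ for the Carnot--Carath\'eodory distance, $Q=2n+2$, and $q=\frac{2Q}{Q-2}=2+\frac2n$.

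\subsection{The Heisenberg group}

On $\H^n=\C^n\times\R$, with the product $(z,t)(z',t')=(z+z',t+t'+\operatorname{Im}z\cdot\bar z')$, we use
$$\theta_0=dt+\tfrac i2(z_\alpha d\bar z_\alpha-\bar z_\alpha dz_\alpha),\qquad Z_\alpha=\partial_{z_\alpha}+\tfrac i2\bar z_\alpha\partial_t,\qquad\delta_\lambda(z,t)=(\lambda z,\lambda^2t).$$
The frame $Z_\alpha$ is unitary. Let $\rho=\big||z|^2-2it\big|^{1/2}$. For $\mu>0$ and $\xi\in\H^n$ let
$$P=\mu^2+|z|^2-2it,\qquad U_\mu=(4n(n+1))^{n/2}\frac{\mu^n}{|P|^n},\qquad U_{\xi,\mu}=U_\mu(\xi^{-1}\,\cdot\,),\qquad U=U_1 .$$
Then $|P|$ is comparable to $(\mu+\rho)^2$, and
\begin{equation}\label{DerU}
Z_\alpha P=2\bar z_\alpha,\qquad Z_\alpha\bar P=0,\qquad Z_\alpha U_\mu=-n\,\bar z_\alpha U_\mu/P .
\end{equation}
It follows that $-b\Delta_bU_\mu=U_\mu^{q-1}$. We set
$$m=\int U^q=b\int|\nabla U|^2,\qquad E=m/Q .$$

Let $\mathscr D$ be the completion of $C_c^\infty(\H^n)$ for the norm $\N{\nabla u}_2$. Let $V_1,\dots,V_{2n+3}$ be the partial derivatives of $(\xi,\nu,s)\mapsto sU_{\xi,\nu}$ at $(0,1,1)$; they are linearly independent. We use three known results.

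\begin{theorem}\label{Known}\leavevmode
\begin{enumerate}
\item \textup{\cite{JL2}} The inequality $b\int|\nabla u|^2\ge m^{2/Q}\N u_q^2$ holds on $\mathscr D$. The positive solutions $u\in L^q(\H^n)$ of $-b\Delta_bu=u^{q-1}$ are the functions $U_{\xi,\mu}$.
\item \textup{(See \cite{MU}.)} If $V\in\mathscr D$ and $\int U^{q-2}V_lV=0$ for all $l$, then
$$b\int|\nabla V|^2\ge\Big(1+\frac4n\Big)\int U^{q-2}V^2 .$$
\item \textup{\cite{Be}} A bounded sequence in $\mathscr D$ has a subsequence of the form
$$w_j=\sum_{l\le L}g_j^lw^l+r_j^L,\qquad\lim_{L\to\infty}\limsup_{j\to\infty}\N{r_j^L}_q=0 .$$
Here the $g_j^l$ are isometries of $\mathscr D$ induced by translations and dilations, mutually divergent for different $l$, and $(g_j^l)^{-1}w_j\rightharpoonup w^l$.
\end{enumerate}
\end{theorem}

The second statement comes from the Cayley transform. The eigenvalues of $-b\Delta_b$ with weight $U^{q-2}$ are $(1+\frac{2j}n)(1+\frac{2j'}n)$, $j,j'\ge0$, and the $V_l$ span the first two eigenspaces.

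\subsection{Function spaces and Palais--Smale sequences}

Let $X=S^{1,2}(M)$ be the Folland--Stein space. It embeds in $L^q$, and compactly in $L^2$. The regularity theory of \cite[Section 5]{JL1} rests only on the Sobolev inequality, on subelliptic estimates and on the strong maximum principle. These hold for all sums of squares of H\"ormander vector fields \cite{RS,Bo}. In particular a nonnegative weak solution of $L_hu=cu^{q-1}$ is either zero, or smooth and positive.

\begin{lemma}\label{Minimizer}
If $Y=\inf\{\int b|\nabla u|^2+hu^2:\N u_q=1\}<m^{2/Q}$, then $Y$ is attained by a smooth positive function.
\end{lemma}

\begin{proof}
Take a minimizing sequence $u+v_j\ge0$ with $v_j\rightharpoonup0$ and $\N{v_j}_q^q\to\beta$. Darboux charts and a partition of unity give, for every $\epsilon>0$,
$$m^{2/Q}\N v_q^2\le(1+\epsilon)\,b\int|\nabla v|^2+C_\epsilon\int v^2 .$$
By the Brezis--Lieb lemma, $Y\ge Y(1-\beta)^{2/q}+m^{2/Q}\beta^{2/q}$. This forces $\beta=0$.
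\end{proof}

From now on $L_h$ is coercive. We put
$$\N u^2=\int b|\nabla u|^2+hu^2,\qquad I(u)=\frac12\N u^2-\frac1q\int u_+^q .$$
The functional $I$ is of class $C^2$, with $I''$ bounded on bounded sets. Its nonzero critical points are the solutions of \eqref{Eq}, and for them $I(u)=\frac1Q\int u^q$. We need the following form of Struwe's theorem \cite{St}.

\begin{lemma}\label{PS}
If $I(u_j)\to c$ and $I'(u_j)\to0$, then $c=I(u)+pE$ for some critical point $u$ and some integer $p\ge0$.
\end{lemma}

\begin{proof}
The sequence is bounded, because $I(u_j)-\frac1qI'(u_j)u_j=\frac1Q\N{u_j}^2$. Testing with $(u_j)_-$ shows that $(u_j)_-\to0$ in $X$. Along a subsequence, $u_j$ converges weakly to a critical point $u$, and $|u_j-u|^q$ converges to a measure $\mathfrak m$. By the Brezis--Lieb lemma,
$$c=\lim\frac1Q\int|u_j|^q=I(u)+\frac1Q\mathfrak m(M).$$

Fix $x\in M$ and a Darboux chart centred at $x$ in which $J(x)$ is standard. Apply part 3 of Theorem \ref{Known} to $w_j=\chi(u_j-u)$, where $\chi$ is a cut-off equal to $1$ near $0$. Since $w_j\to0$ in $L^2$ with bounded supports, every nonzero profile $w^l$ has scales tending to $0$. We may assume that its centres tend to a point $p_l$. Hence $\mathfrak m=\sum_l\N{w^l}_q^q\,\delta_{p_l}$ near $x$, where $\delta_{p_l}$ is the Dirac mass.

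If $p_l=0$, the rescaled operators converge to the flat one. Testing $I'(u_j)$ with rescaled test functions then shows that $w^l\ge0$ solves $-b\Delta_bw=w^{q-1}$ on $\H^n$, so $\N{w^l}_q^q=m$. Since $x$ is arbitrary, $\mathfrak m$ is purely atomic and the mass of each atom is a multiple of $m$.
\end{proof}

\section{An energy expansion}

By Lemma \ref{Charts}, every point has a neighbourhood $O$ with a smooth family of \emph{normal Darboux charts} $\kappa_x:\{\rho<r_0\}\to M$, $x\in\overline O$. This means that $\kappa_x(0)=x$, that $\kappa_x^*\theta=\theta_0$, and that the $(1,0)$-forms are spanned by $dz_\alpha-\psi_{\alpha\beta}d\bar z_\beta$, where
\begin{equation}\label{Normal}
\psi_{\alpha\beta}=\psi_{\beta\alpha}=a_{\alpha\beta\gamma}\bar z_\gamma+O(\rho^2),\qquad a_{\alpha\beta\gamma}+a_{\beta\gamma\alpha}+a_{\gamma\alpha\beta}=0 .
\end{equation}
Contracting the last identity with $\bar a_{\alpha\beta\gamma}$ gives
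\begin{equation}\label{Cross}
a_{\alpha\beta\gamma}\bar a_{\alpha\gamma\beta}=-\tfrac12|a|^2 .
\end{equation}
In Lemma \ref{Formulas} we prove that in these charts
\begin{gather}
|\nabla u|^2=2|Zu|^2+4\Re(\psi_{\alpha\beta}Z_\alpha uZ_\beta u)+4|\psi Zu|^2+O(|\psi|^3|Zu|^2),\label{Gradient}\\
|N|^2(x)=3|a|^2,\qquad R(x)=-2\Re Z_\alpha Z_\beta\psi_{\alpha\beta}(0)+2|a|^2 .\label{Curvature}
\end{gather}

Let $\chi=\chi(\rho)$ be a cut-off with small support, equal to $1$ near $0$. Define
$$B_{x,\mu}=(\chi U_\mu)\circ\kappa_x^{-1},\qquad\e(\mu)=\begin{cases}\mu^2\log(1/\mu)&\text{if }n=1,\\ \mu^2&\text{if }n\ge2.\end{cases}$$
Writing $B=B_{x,\mu}$, direct integration shows that $\int B^2$ is comparable to $\e(\mu)$, that $\int\rho B^2=o(\e(\mu))$, and that $\int B^q=m+O(\mu^Q)$.

\begin{proposition}\label{Expansion}
As $\mu\to0$, uniformly in $x\in\overline O$,
$$\N B^2=m+(h-h_*)(x)\int B^2+o(\e(\mu)),\qquad\N{I'(B)}^2=o(\e(\mu)).$$
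\end{proposition}

\begin{proof}
We insert $B$ in \eqref{Gradient} and multiply by $b$. The terms containing derivatives of $\chi$ are $O(\mu^{2n})=o(\e(\mu))$. Since $\rho|ZU_\mu|\lesssim U_\mu$, the terms of size $\rho^3\chi^2|ZU_\mu|^2$ also contribute $o(\e(\mu))$. The first term of \eqref{Gradient} gives $m+O(\mu^{2n})$.

For the second term, \eqref{DerU} gives
$$4b\,Z_\alpha U_\mu Z_\beta U_\mu=8n(n+1)\frac{\bar z_\alpha\bar z_\beta}{P^2}U_\mu^2=2Z_\alpha Z_\beta(U_\mu^2).$$
After two integrations by parts, its contribution is
$$2\Re Z_\alpha Z_\beta\psi_{\alpha\beta}(0)\int B^2+o(\e(\mu)).$$

In the third term we may replace $\psi_{\alpha\beta}$ by $a_{\alpha\beta\gamma}\bar z_\gamma$. If $n=1$ then $a=0$, so let $n\ge2$. The mean of $\bar z_\beta\bar z_\gamma z_{\beta'}z_{\gamma'}$ on the unit sphere of $\C^n$ is
$$\frac{\delta_{\beta\beta'}\delta_{\gamma\gamma'}+\delta_{\beta\gamma'}\delta_{\gamma\beta'}}{n(n+1)} .$$
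By \eqref{Cross}, the mean of $\sum_\alpha|a_{\alpha\beta\gamma}\bar z_\beta\bar z_\gamma|^2$ is therefore $\frac{|a|^2}{2n(n+1)}$. Since $4bn^2=8n(n+1)$, the third term contributes
$$4|a|^2\int_{\H^n}\frac{|z|^4}{|P|^2}U_\mu^2+o(\mu^2).$$
Integrating first in $t$ and then in $|z|^2$, and writing $\mathrm B$ for Euler's beta function,
$$\frac{\int|z|^4|P|^{-2n-2}}{\int|P|^{-2n}}=\frac{2n-1}{2n}\cdot\frac{\mathrm B(n+2,n-1)}{\mathrm B(n,n-1)}=\frac{n+1}{4n}.$$
Altogether
$$\N B^2=m+\Big(h(x)+2\Re Z_\alpha Z_\beta\psi_{\alpha\beta}(0)+\frac{n+1}n|a|^2\Big)\int B^2+o(\e(\mu)).$$
By \eqref{Curvature}, the bracket equals $h-R+\frac{3n+1}{n}|a|^2=h-h_*$ at $x$.

We turn to the second estimate. By \eqref{Gradient}, $L_h$ is the sum of four operators: the flat one, multiplication by $h$, a horizontal operator in divergence form with smooth coefficients of size $O(\rho^2)$, and
$$u\mapsto-4b\Re Z_\beta(a_{\alpha\beta\gamma}\bar z_\gamma Z_\alpha u).$$
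The last one annihilates $U_\mu$. Indeed, by \eqref{DerU}, $Z_\beta(a_{\alpha\beta\gamma}\bar z_\gamma Z_\alpha U_\mu)$ is a multiple of $a_{\alpha\beta\gamma}\bar z_\alpha\bar z_\beta\bar z_\gamma=0$. Hence
$$|L_hB-B^{q-1}|\lesssim U_\mu\lesssim\mu^p\rho^{-n-p}\quad\text{on }\operatorname{supp}\chi,\qquad0\le p\le n .$$
The function $\rho^{-n-p}$ is locally in $L^{q/(q-1)}$ if $p<2$, and then $\N{I'(B)}\lesssim\mu^p$. Take $p=1$ if $n=1$, and $p=\frac32$ otherwise.
\end{proof}

We also need bubbles depending continuously on $x\in M$. Cover $M$ by finitely many sets $O_j$ as above, with bubbles $B^j_{x,\mu}$, and take a subordinate partition of unity $\pi_j$. Put
$$W_{x,\mu}=\sum_j\pi_j(x)B^j_{x,\mu}.$$

\begin{lemma}\label{Global}
There are $c,C,r_1>0$ such that the following holds for all $x\in M$ and all small $\mu$.
\begin{enumerate}
\item $\int W_{x,\mu}^2\le C\e(\mu)$, and $I(sW_{x,\mu})\le E-c(s-1)^2+C\e(\mu)$ for $s\in[\frac12,2]$.
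\item $W_{x,\mu}\le C\mu^n(\mu+\dist(x,\cdot))^{-2n}$. The reverse inequality holds, with $c$ in place of $C$, where $\dist(x,\cdot)\le r_1$.
\item If $\mu\le r\le r_1$, the integral of $|\nabla W_{x,\mu}|^2$ over $\{r/C\le\dist(x,\cdot)\le Cr\}$ is at least $c(\mu/r)^{2n}$.
\item Let $\kappa_y$, $y\in\overline O$, be a family of normal charts, and let $x=\kappa_y(\delta_\lambda\xi)$ and $\mu=\nu\lambda$. As $\lambda\to0$,
$$\lambda^nW_{x,\mu}\circ\kappa_y\circ\delta_\lambda\to U_{\xi,\nu}\quad\text{in }L^q(\H^n),$$
uniformly in $y$ and locally uniformly in $(\xi,\nu)\in\H^n\times(0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement 2 holds for each $B^j$, because in a Darboux chart the distance between $p$ and $p'$ is comparable to $\rho(p^{-1}p')$.

Fix one of the charts centred at $x$, with bubble $B$. By Lemma \ref{Transition}, the function $P$ of any other such chart is $P+f(z)$, with $f$ smooth and $f=O(|z|^3)$. The quotient of the two functions $U_\mu$ is $|1+f/P|^{-n}$. It equals $1+O(\rho)$ and has bounded horizontal gradient. So $w=W_{x,\mu}-B$ satisfies $|w|+|\nabla w|\lesssim U_\mu$, and $\N w^2\lesssim\e(\mu)$.

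By \eqref{DerU}, the integral of $|\nabla B|^2$ over $\{r\le\rho\le2r\}$ is comparable to $(\mu/r)^{2n}$, while that of $|\nabla w|^2$ is $O(r^2(\mu/r)^{2n})$. This gives statement 3.

By Proposition \ref{Expansion}, $I(sB)=(\frac{s^2}2-\frac{s^q}q)m+O(\e(\mu))$, and
$$I'(sB)w=sI'(B)w+(s-s^{q-1})\int B^{q-1}w=O\big(\e(\mu)+|s-1|\e(\mu)^{1/2}\big).$$
Statement 1 follows from Taylor's formula and Young's inequality.

In statement 4, pointwise convergence follows from Lemma \ref{Transition} and the $U(n)$-invariance of $U_\nu$. Statement 2 provides the dominating function $CU$.
\end{proof}

\section{Min-max analysis}

In this section we assume the hypotheses of Theorem \ref{General}. We fix an open set $O$ with a family of normal charts, such that $h>h_*$ on $\overline O$.

\subsection{Many bubbles on a curve}

\begin{lemma}\label{Fibres}
There is a continuous map $\varphi:M\to\R^{2n}$ with the following properties. For $0<r\le1$, every fibre of $\varphi$ is covered by at most $Cr^{-2}$ sets of diameter at most $r$. In suitable smooth coordinates on some ball $O'\subset O$, $\varphi$ is the projection $\R^{2n+1}\to\R^{2n}$.
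\end{lemma}

\begin{proof}
Take a smooth triangulation of $M$. Send its vertices to points of $\R^{2n}$ in general position, and extend affinely. On each top-dimensional simplex $\varphi$ has rank $2n$, so a fibre meets the simplex in at most one segment. Thus a fibre consists of a bounded number of arcs of bounded Riemannian length. The first claim follows, since $\dist$ is at most a constant times the square root of a Riemannian distance. For the second, take $O'$ in the interior of a top-dimensional simplex.
\end{proof}

For $x\in M^k$, $s\in[\frac12,2]^k$ and small $\mu$, define
$$\Phi(x,s,\mu)=\Big(\sum_{i=1}^ku_i^q\Big)^{1/q},\qquad u_i=s_iW_{x_i,\mu}.$$
Using this combination instead of the sum makes the estimates uniform in $k$. The function $\Phi$ is Lipschitz, and $\nabla\Phi=\sum(u_i/\Phi)^{q-1}\nabla u_i$ where $\Phi>0$. Where $\Phi=0$, all the $\nabla u_i$ vanish. By dominated convergence, $\Phi$ is a continuous map into $X$. It is invariant under permutations of the pairs $(x_i,s_i)$. Set
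$$\mu_k=k^{-\frac12-\frac1{4n}},\qquad\gamma_k=k^{-\frac1{4n}},$$
so that $k\e(\mu_k)=o(\gamma_k)$.

\begin{proposition}\label{Upper}
For all large $k$ and all $\mu\le\mu_k$,
$$I(\Phi)\le kE+Ck\e(\mu)\le kE+\gamma_k .$$
Moreover $I(\Phi)<kE$ in each of the following cases:
\begin{enumerate}
\item[(a)] $s_i\in\{\frac12,2\}$ for some $i$;
\item[(b)] $x_i=x_j$ for some $i\ne j$;
\item[(c)] $\mu=\mu_k$ and $\varphi(x_1)=\dots=\varphi(x_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof the constants do not depend on $k$. Since $\sum(u_i/\Phi)^q=1$, the Cauchy--Schwarz inequality gives
$$|\nabla\Phi|^2\le\sum_i(u_i/\Phi)^{q-2}|\nabla u_i|^2 .$$
Also $\Phi^2\le\sum u_i^2$ and $\int\Phi^q=\sum\int u_i^q$. By statement 1 of Lemma \ref{Global},
\begin{equation}\label{Gain}
I(\Phi)\le kE+Ck\e(\mu)-c\sum_i(s_i-1)^2-\sum_iG_i,
\end{equation}
where
$$G_i=\frac b2\int\Big(1-(u_i/\Phi)^{q-2}\Big)|\nabla u_i|^2\ge0 .$$
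This proves the first claim and case (a).

Suppose that $\dist(x_i,x_j)\le r$ for some $j\ne i$, where $r\ge\mu$ is small. On the shell around $x_i$ in statement 3 of Lemma \ref{Global}, statement 2 gives $u_j\gtrsim\mu^nr^{-2n}\gtrsim u_i$. Hence $u_i/\Phi\le1-c$ there, and
$$G_i\ge c(\mu/r)^{2n}.$$
Taking $r=\mu$ proves case (b).

In case (c) take $r=C_1k^{-1/2}$, with $C_1$ so large that the common fibre is covered by at most $k/2$ sets of diameter at most $r$. Then at least $k/2$ of the points have another one within distance $r$. So $\sum G_i\gtrsim k(\mu_k/r)^{2n}\gtrsim k^{1/2}$, and \eqref{Gain} concludes the proof.
\end{proof}

\subsection{The energy barrier}

Fix $k=2^D$ so large that Proposition \ref{Upper} holds and $\gamma_k<E$. From now on constants may depend on $k$.

Identify the indices $1,\dots,k$ with the words $i=(i_1,\dots,i_D)\in\{\pm1\}^D$, that is, with the leaves of a binary tree. To each of the $k-1$ words $w$ of length less than $D$ assign a unit vector $e_w\in S^{2n}\subset\R^{2n+1}$. In the coordinates of $O'$, with centre $y_0$ and a small $\ell>0$, put
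$$y_i=y_0+\ell\sum_{j=1}^{D}10^{-j}\,i_j\,e_{(i_1,\dots,i_{j-1})}.$$
Let $\mathscr P\subset(O')^k$ be the set of the configurations $y=(y_i)$ so obtained. The points $y_i$ are always distinct. Hence the automorphism group $\mathscr G$ of the tree, which has order $2^{k-1}$, acts freely on $\mathscr P$ by permuting the points.

The vector $e_w$ is a fixed multiple of the difference between the means of the $y_i$ over the two subtrees below $w$. So $(e_w)\mapsto y$ is the restriction of a linear isomorphism from $(\R^{2n+1})^{k-1}$ to $(\R^{2n+1})^k$ modulo the diagonal. In particular $\mathscr P\cong(S^{2n})^{k-1}$.

For $x\in M^k$, write $[\varphi(x)]$ for the class of $(\varphi(x_1),\dots,\varphi(x_k))$ in $(\R^{2n})^k$ modulo the diagonal. On $\mathscr P$ this map is, up to a linear isomorphism, the product of the $k-1$ projections $S^{2n}\to\R^{2n}$. Therefore
\begin{equation}\label{OneOrbit}
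\text{$y\mapsto[\varphi(y)]$ has $2^{k-1}$ zeros on $\mathscr P$, all nondegenerate, forming one $\mathscr G$-orbit.}
\end{equation}

Choose $r_2$ so small that the sets $K_i=\kappa_{y_i}(\{\rho\le3r_2\})$ are pairwise disjoint for every $y\in\mathscr P$. From now on the bubbles $B$ are built with a cut-off $\chi$ supported in $\{\rho\le r_2\}$; the functions $W$ and $\Phi$ are unchanged. For $y\in\mathscr P$ and $\lambda\in(0,1)^k$ let
$$\sigma=\sigma(y,\lambda)=\sum_{i=1}^kB_{y_i,\lambda_i},\qquad\zeta_{i,l}=\Big(\chi\,\lambda_i^{-n-2}\,(U^{q-2}V_l)\circ\delta_{1/\lambda_i}\Big)\circ\kappa_{y_i}^{-1}.$$

\begin{proposition}\label{Lower}
There are $\lambda_*,r_*,c_*>0$ with the following property. Let $y\in\mathscr P$ and $\lambda\in(0,\lambda_*]^k$. If $v\in X$ satisfies $\N v_q\le r_*$ and $\int v\,\zeta_{i,l}=0$ for all $i,l$, then
$$I(\sigma+v)\ge kE+c_*\Big(\sum_i\e(\lambda_i)+\N v_q^2\Big).$$
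\end{proposition}

\begin{proof}
We first show that if $\lambda_*$ is small, the orthogonality conditions imply
\begin{equation}\label{Coercive}
(q-1)\int\sigma^{q-2}v^2\le\frac{n+3}{n+4}\N v^2 .
\end{equation}
Take a sequence of data with all $\lambda_i\to0$ and $\N v=1$. Along a subsequence, $v\rightharpoonup v_\infty$ in $X$, and $\lambda_i^nv\circ\kappa_{y_i}\circ\delta_{\lambda_i}$ converges locally weakly to some $v^i\in\mathscr D$. The rescalings of $v_\infty$ tend locally to zero, and
$$1=\N{v_\infty}^2+b\int|\nabla(v-v_\infty)|^2+o(1).$$
Since the $K_i$ are disjoint, it follows that $\sum_ib\int|\nabla v^i|^2\le1$.

The orthogonality conditions pass to the limit, giving $\int U^{q-2}V_lv^i=0$. By local compactness in $L^2$, and because $U^{q-2}\in L^{Q/2}$,
$$\int\sigma^{q-2}v^2\to\sum_i\int U^{q-2}(v^i)^2 .$$
By part 2 of Theorem \ref{Known}, the limit of the left side of \eqref{Coercive} is at most $\frac{n+2}{n+4}$. This proves \eqref{Coercive}.

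Now expand:
$$I(\sigma+v)=I(\sigma)+I'(\sigma)v+\frac12\N v^2-\frac{q-1}2\int\sigma^{q-2}v^2+O\big(\N v_q^{\min(q,3)}\big).$$
The bubbles have disjoint supports, and $h>h_*$ on $\overline O$. So Proposition \ref{Expansion} gives
$$I(\sigma)\ge kE+c\sum_i\e(\lambda_i),\qquad\N{I'(\sigma)}^2=o\Big(\sum_i\e(\lambda_i)\Big).$$
The claim follows from \eqref{Coercive} and the inequalities of Young and Sobolev.
\end{proof}

\subsection{A Borsuk--Ulam argument}

Consider the map
$$f(\xi,\nu,s)=\Big(\int(sU_{\xi,\nu}-U)\,U^{q-2}V_l\Big)_{l}\in\R^{2n+3}.$$
Its differential at $(0,1,1)$ is a Gram matrix of the $V_l$, so it is invertible. Fix a small closed ball $\mathscr B$ around $(0,1,1)$ in which $f$ has no other zero.

The function $U_{\xi,\nu}$ tends weakly to zero in $L^q$ as $(\xi,\nu)$ leaves the compact subsets of $\H^n\times(0,\infty)$. Hence we may decrease $r_*$ and $\lambda_*$ so that
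\begin{gather}
s\in[\tfrac12,2],\quad\N{sU_{\xi,\nu}-U}_q\le r_*\quad\Longrightarrow\quad(\xi,\nu,s)\in\operatorname{int}\mathscr B,\label{Close}\\
\N{B_{y_i,\lambda_i}}_q\ge2r_*\quad\text{for }\lambda_i\le\lambda_* .\label{Heavy}
\end{gather}

Let $\mathscr C\subset M^k$ be the set of $k$-tuples of distinct points, and let
$$\mathscr M=\mathscr P\times(0,\lambda_*)^k\times\mathscr C\times(\tfrac12,2)^k,$$
with points $(y,\lambda,x,s)$. The group $\Gamma=\mathscr G\times\mathfrak S_k$ acts freely on $\mathscr M$: the first factor permutes $(y,\lambda)$, and the second permutes $(x,s)$. For $u\in X$ put
$$F(y,\lambda,x;u)=\bigg(\Big(\int(u-\sigma)\zeta_{i,l}\Big)_{i,l},\ [\varphi(x)]\bigg).$$
This map is equivariant, with values in a representation $\mathbf V$ of $\Gamma$, and
$$\dim\mathbf V=k(2n+3)+2n(k-1)=\dim\mathscr M .$$
Let $\Omega_\mu\subset\mathscr M$ be the open set where $\N{\Phi(x,s,\mu)-\sigma(y,\lambda)}_q<r_*$. On it define the equivariant map $F_\mu=F(y,\lambda,x;\Phi(x,s,\mu))$.

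\begin{lemma}\label{Degree}
For all small $\mu$ there is a closed coordinate ball in $\Omega_\mu$, with pairwise disjoint $\Gamma$-translates, such that the interiors of these translates contain all the zeros of $F_\mu$ in $\Omega_\mu$, and $F_\mu$ has degree $\pm1$ on the ball.
\end{lemma}

\begin{proof}
Embed $\mathscr P\times\mathscr B^k$ in $\mathscr M$ by sending $(y,(\xi_i,\nu_i,s_i)_i)$ to the point with
$$\lambda_i=\mu/\nu_i,\qquad x_i=\kappa_{y_i}(\delta_{\lambda_i}\xi_i).$$
We claim that for small $\mu$ every point of $\Omega_\mu$ lies in the image, after a permutation of $(x,s)$.

Take a sequence of points of $\Omega_\mu$ with $\mu\to0$. At a fixed distance from all the $x_j$ we have $\Phi=O(\mu^n)$. So by \eqref{Heavy} each of the $k$ disjoint sets $\kappa_{y_i}(\{\rho\le2r_2\})$ eventually contains one of the $x_j$, and hence exactly one. Call it $x_i$. Then
\begin{equation}\label{Split}
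\Phi=s_iW_{x_i,\mu}+O(\mu^n)\ \text{ on }K_i,\qquad\Phi=O(\mu^n)\ \text{ outside }\textstyle\bigcup_iK_i,
\end{equation}
and $\N{s_iW_{x_i,\mu}-B_{y_i,\lambda_i}}_q\le r_*+o(1)$.

Define $(\xi_i,\nu_i)$ by the formulas above. If it left every compact set along a subsequence, statement 2 of Lemma \ref{Global} would give
$$\int B_{y_i,\lambda_i}^{q-1}W_{x_i,\mu}\lesssim\int U^{q-1}U_{\xi_i,\nu_i}\to0 .$$
By H\"older's inequality we would get $\N{B_{y_i,\lambda_i}}_q\le r_*+o(1)$, against \eqref{Heavy}. So $(\xi_i,\nu_i)$ stays in a compact set, and $\lambda_i\to0$. By statement 4 of Lemma \ref{Global} and \eqref{Close}, every limit point of $(\xi_i,\nu_i,s_i)$ is interior to $\mathscr B$. This proves the claim.

On $\mathscr P\times\mathscr B^k$, formula \eqref{Split} and the same statement 4 give, uniformly as $\mu\to0$,
$$F_\mu\to F_0=\big((f(\xi_i,\nu_i,s_i))_i,\ [\varphi(y)]\big),\qquad\N{\Phi-\sigma}_q^q\to\sum_i\N{s_iU_{\xi_i,\nu_i}-U}_q^q .$$
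By \eqref{OneOrbit}, the zeros of $F_0$ are nondegenerate and form one orbit of the diagonal subgroup $\mathscr G\subset\Gamma$. Take a small ball around one of them. For small $\mu$ it lies in $\Omega_\mu$ by the second limit, and it has the other required properties by the first.
\end{proof}

\begin{proposition}\label{Level}
$I$ has a Palais--Smale sequence at some level in $(kE,kE+\gamma_k]$.
\end{proposition}

\begin{proof}
Suppose not, and let $\eta=\min\{\gamma_k,\,c_*\e(\lambda_*),\,c_*r_*^2\}$. Then $\N{I'}$ is bounded away from zero on $\{kE+\eta/4\le I\le kE+\gamma_k\}$. A truncated negative gradient flow gives a continuous map
$$\mathscr F:\{I\le kE+\gamma_k\}\to\{I\le kE+\eta/2\}$$
which does not increase $I$ and is the identity on $\{I\le kE+\eta/4\}$.

Choose $\mu_0<\mu_k$ so small that Lemma \ref{Degree} holds and that $I(\Phi(x,s,\mu_0))\le kE+\eta/4$ for all $(x,s)$. This is possible by Proposition \ref{Upper}. The same proposition shows that
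$$\Psi=\mathscr F\circ\Phi:M^k\times[\tfrac12,2]^k\times[\mu_0,\mu_k]\to X$$
is well defined. It is continuous and $\mathfrak S_k$-invariant, and it equals $\Phi$ for $\mu=\mu_0$. The set
$$\Omega=\big\{(y,\lambda,x,s,\mu)\in\mathscr M\times[\mu_0,\mu_k):\N{\Psi(x,s,\mu)-\sigma(y,\lambda)}_q<r_*\big\}$$
is a manifold with boundary $\Omega_{\mu_0}$, on which $\Gamma$ acts freely. The equivariant map $\widehat F=F(y,\lambda,x;\Psi(x,s,\mu))$ extends $F_{\mu_0}$ to $\Omega$.

We claim that the zero set of $\widehat F$ is compact. Take a sequence of zeros, and pass to a subsequence along which all the parameters converge. No $\lambda_i$ tends to zero. Otherwise $\int B_{y_i,\lambda_i}^{q-1}\Psi\to0$, because the image of $\Psi$ is compact in $L^q$, and this contradicts \eqref{Heavy} as in the previous proof. So Proposition \ref{Lower} applies at the limit point, with $v=\Psi-\sigma$:
$$kE<kE+c_*\Big(\sum_i\e(\lambda_i)+\N v_q^2\Big)\le I(\Psi)\le\min\{I(\Phi),\,kE+\eta/2\}.$$
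By the choice of $\eta$, we have $\lambda_i<\lambda_*$ for all $i$, and $\N v_q<r_*$. Moreover $I(\Phi)>kE$ and $[\varphi(x)]=0$. By Proposition \ref{Upper}, it follows that $s\in(\frac12,2)^k$, $x\in\mathscr C$ and $\mu<\mu_k$. So the limit point belongs to $\Omega$, and the claim is proved.

Regard $\widehat F$ as a section of the vector bundle $\Omega\times_\Gamma\mathbf V$ over $\Omega/\Gamma$, whose rank is $\dim\Omega-1$. On a compact neighbourhood of its zero set, approximate it uniformly by a smooth section which is transverse to zero, also along $\partial\Omega/\Gamma$. The zeros of the approximation form a compact one-dimensional manifold. Its boundary consists of the zeros in $\Omega_{\mu_0}/\Gamma$, so their number is even. By Lemma \ref{Degree} it is odd, a contradiction.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{General}]
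By Proposition \ref{Level} and Lemma \ref{PS}, for every large power of two $k$ there is a critical point $u_k$ with
$$I(u_k)\in E\,\mathbf Z+(0,\gamma_k].$$
Since $\gamma_k<E$, $u_k$ is not zero, so it solves \eqref{Eq}. Since $\gamma_k\to0$, along a subsequence the numbers $I(u_k)=\frac1Q\int u_k^q$ are pairwise different.

Suppose that a further subsequence is bounded in $L^\infty$. The operator $L_h^{-1}$ is compact on $C^0(M)$, so we may assume that $u_k\to u$ uniformly. The Sobolev inequality bounds $\N{u_k}_q$ from below, so $u$ is a positive solution.

Near $u$, the map $v\mapsto v-L_h^{-1}(v^{q-1})$ is real-analytic on $C^0(M)$, and its differential is Fredholm. By Lyapunov--Schmidt reduction, its zero set near $u$ is a finite-dimensional real-analytic set. Such a set is locally connected by piecewise $C^1$ arcs (see \cite{BiM}). These arcs are also piecewise $C^1$ in $X$, since $v=L_h^{-1}(v^{q-1})$ along them. They consist of critical points, so $I$ is constant along them. Hence $I(u_k)=I(u)$ for large $k$, a contradiction.
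\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The function $R^\tau-h_*=(1+\frac1{3n}-\tau)|N|^2$ is positive somewhere, so Theorem \ref{General} applies with $h=R^\tau$. The volume of $u^{2/n}\theta$ is $\int u^q$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Existence} and \ref{Potentials}]
Let $L_h$ be coercive. If $h>h_*$ somewhere, Theorem \ref{General} applies. If $h<h_*$ at a point $x$, Proposition \ref{Expansion} gives $\N{B_{x,\mu}}^2<m^{2/Q}\N{B_{x,\mu}}_q^2$ for small $\mu$, and Lemma \ref{Minimizer} provides a solution.

In both corollaries, the remaining case $h\equiv h_*$ occurs only when $N\equiv0$ and $h\equiv R$. It is covered by the theorem that every closed strictly pseudoconvex CR manifold has a contact form of constant Webster curvature \cite{JL1,JL3,G,GY}.

If $L_h$ is not coercive, then $Y\le0$ in Lemma \ref{Minimizer}. For $h=R^\tau$ the minimizer gives a contact form with constant $R^\tau$. For any such $h$, testing with the first eigenfunction of $L_h$ shows that \eqref{Eq} has no solution.
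\end{proof}

\appendix
\section{Some computations in normal Darboux coordinates}

A local diffeomorphism of $\H^n$ which fixes $0$ and preserves $\theta_0$ commutes with $\partial_t$. So it has the form
\begin{equation}\label{Strict}
(z,t)\mapsto(g(z),\,t+\gamma(z)),
\end{equation}
where $g$ is symplectic and $d\gamma=\vartheta-g^*\vartheta$, with $\vartheta=\theta_0-dt$. Conversely, every symplectic germ $g$ fixing $0$ has such a lift. Linear symplectic maps preserve $\vartheta$, and therefore $\gamma=O(|z|^3)$.

\begin{lemma}\label{Charts}
Every point of $M$ has a neighbourhood with a smooth family of normal Darboux charts.
\end{lemma}

\begin{proof}
Start from one Darboux chart for $\theta$. Compose it with a left translation and a linear symplectic map, depending smoothly on $x$, so that $0$ corresponds to $x$ and $J(x)$ is standard. Then the $(0,1)$-vectors are spanned by $\bar Z_\beta+\psi_{\alpha\beta}Z_\alpha$, with $\psi(0)=0$. The matrix $\psi$ is symmetric, because $d\theta$ vanishes on pairs of $(0,1)$-vectors. Write
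$$\psi_{\alpha\beta}=a_{\alpha\beta\gamma}\bar z_\gamma+a'_{\alpha\beta\gamma}z_\gamma+O(\rho^2).$$

Let $f(z,\bar z)$ be a real homogeneous cubic polynomial. Its Hamiltonian flow at time one is $g_\alpha=z_\alpha+i\,\partial f/\partial\bar z_\alpha+O(|z|^3)$. Pulling back the forms $dz_\alpha-\psi_{\alpha\beta}d\bar z_\beta$ by the lift of $g$ replaces $\psi_{\alpha\beta}$ by
$$\psi_{\alpha\beta}-i\frac{\partial^2f}{\partial\bar z_\alpha\partial\bar z_\beta}+O(\rho^2).$$
The choice
$$f=2\Re\Big(-\tfrac i6a_{\alpha\beta\gamma}\bar z_\alpha\bar z_\beta\bar z_\gamma-\tfrac i2a'_{\alpha\beta\gamma}\bar z_\alpha\bar z_\beta z_\gamma\Big)$$
removes $a'$ and the totally symmetric part of $a$. This gives \eqref{Normal}.
\end{proof}

\begin{lemma}\label{Transition}
Let $\kappa$ and $\kappa'$ be two families of normal charts, and let $x=\kappa_y(p)$. Then $\kappa_y^{-1}\circ\kappa'_x$ is a map of the form \eqref{Strict} followed by the left translation by $p$. The derivatives of $g$ and $\gamma$ are uniformly bounded, $\gamma=O(|z|^3)$, and $dg(0)$ is at distance $O(\rho(p))$ from $U(n)$. In particular $dg(0)$ is unitary if $x=y$.
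\end{lemma}

\begin{proof}
Only the statement on $dg(0)$ remains to be checked. This symplectic map carries the standard complex structure to the one defined by $\psi(p)=O(\rho(p))$.
\end{proof}

\begin{lemma}\label{Formulas}
Formulas \eqref{Gradient} and \eqref{Curvature} hold in a normal Darboux chart.
\end{lemma}

\begin{proof}
The $(0,1)$-vector $c_\beta(\bar Z_\beta+\psi_{\alpha\beta}Z_\alpha)$ has squared length $|c|^2-|\psi c|^2$. The value of $du$ on it is $c_\beta w_\beta$, where $w=\bar Zu+\psi Zu$. Hence
$$\tfrac12|\nabla u|^2=|w|^2+|\psi\bar w|^2+O(|\psi|^4|w|^2),$$
which gives \eqref{Gradient}.

Let $\eta^\alpha=dz_\alpha-\psi_{\alpha\beta}d\bar z_\beta$, and let $Y_\alpha$ be the dual $(1,0)$-vector fields. Up to errors $O(|\psi|^2)$,
$$Y_\alpha=Z_\alpha+\bar\psi_{\alpha\delta}\bar Z_\delta,\qquad d\bar z_\beta=\bar\eta^\beta+\bar\psi_{\beta\delta}\eta^\delta .$$
With the same error,
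\begin{equation}\label{dEta}
d\eta^\alpha=-\big(Y_\gamma\psi_{\alpha\beta}\,\eta^\gamma+\bar Y_\gamma\psi_{\alpha\beta}\,\bar\eta^\gamma+\partial_t\psi_{\alpha\beta}\,\theta\big)\wedge\big(\bar\eta^\beta+\bar\psi_{\beta\delta}\eta^\delta\big).
\end{equation}
There is a unitary coframe $\theta^\alpha=\eta^\alpha+O(|\psi|^2)$ such that
$$\Lambda:=\theta^1\wedge\dots\wedge\theta^n=e^\phi\,\eta^1\wedge\dots\wedge\eta^n,\qquad\phi=-\tfrac12\log\det(1-\psi\bar\psi)=\tfrac12|\psi|^2+O(|\psi|^4).$$
At the origin, the $(0,2)$-part of $d\theta^\alpha$ is $a_{\alpha\beta\gamma}\,d\bar z_\beta\wedge d\bar z_\gamma$. So, by \eqref{Cross},
$$|N|^2=\sum|a_{\alpha\beta\gamma}-a_{\alpha\gamma\beta}|^2=3|a|^2 .$$

By \eqref{Structure}, the part of $d\Lambda$ divisible by $\Lambda$ is $-\omega\wedge\Lambda$. Comparing with \eqref{dEta}, we find $\omega(T)=O(|\psi|)$ and
\begin{align*}
\omega(\bar Y_\beta)&=-Y_\alpha\psi_{\alpha\beta}+\bar\psi_{\alpha\delta}\bar Y_\beta\psi_{\alpha\delta}-\bar Y_\beta\phi+O(|\psi|^2)\\
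&=-Z_\alpha\psi_{\alpha\beta}+\big(\tfrac12a_{\alpha\delta\beta}-a_{\alpha\beta\delta}\big)\bar a_{\alpha\delta\gamma}z_\gamma+O(\rho^2).
\end{align*}
The form $\omega$ is imaginary, and these formulas show that it vanishes at the origin. Hence, using \eqref{Cross} again,
$$R(x)=2\Re Z_\beta\big(\omega(\bar Y_\beta)\big)(0)=-2\Re Z_\alpha Z_\beta\psi_{\alpha\beta}(0)+2\big(\tfrac12|a|^2+\tfrac12|a|^2\big).$$
This is the second formula in \eqref{Curvature}.
\end{proof}

\begin{remark}\label{Tanno}
Normalize the scalar curvature of Tanno's connection \cite{T} by a factor $\frac12$, so that it equals $R$ on CR manifolds. Its value at $x$ is a $U(n)$-invariant polynomial of weight two in the jet of $\psi$ at $0$. So it does not involve $\partial_t\psi(0)$, and it can be computed for $\psi$ independent of $t$.

In that case it is half the scalar curvature of an almost K\"ahler metric $\exp(S)$ on $\C^n$. In orthonormal coordinates $\operatorname{tr}S=0$, and at the origin $S=0$, $\partial_iS_{ij}=0$ and $|\partial S|^2=8|a|^2$. Its value is therefore
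$$\tfrac12\Big(\partial_i\partial_jS_{ij}-\tfrac14|\partial S|^2\Big)=-2\Re Z_\alpha Z_\beta\psi_{\alpha\beta}(0)-|a|^2=R-|N|^2 .$$
This also gives a check of \eqref{Curvature}. The standard almost K\"ahler metric on the Kodaira--Thurston manifold has $R=0$, $|N|^2=\frac14$ and scalar curvature $-\frac12$.
\end{remark}

\begin{thebibliography}{ATWZ}

\bibitem[A]{A} C. Afeltra, \emph{A compactness result for the CR Yamabe problem in three dimensions}, arXiv:2401.00906.

\bibitem[AHP]{AHP} C. Afeltra, P. T. Ho, A. Pinamonti, \emph{Compactness in dimension five and equivariant noncompactness for the CR Yamabe problem}, arXiv:2603.12157.

\bibitem[AP]{AP} C. Afeltra, A. Pinamonti, \emph{A CR structure with blowing up solutions to the CR Yamabe problem}, arXiv:2501.08782.

\bibitem[ATWZ]{ATWZ} M. Ahmedou, Z. Tang, H. Wang, B. Zhang, \emph{Compactness of solutions to the CR Yamabe problem}, arXiv:2612.32207.

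\bibitem[BB]{BB} A. Bahri, H. Brezis, \emph{Non-linear elliptic equations on Riemannian manifolds with the Sobolev critical exponent}, in Topics in Geometry, Birkh\"auser, 1996.

\bibitem[BC]{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).

\bibitem[Be]{Be} J. Benameur, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev sur le groupe de Heisenberg}, Bull. Belg. Math. Soc. Simon Stevin 15 (2008).

\bibitem[BiM]{BiM} E. Bierstone, P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988).

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).

\bibitem[Br]{Br} S. Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc. 21 (2008).

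\bibitem[BM]{BM} S. Brendle, F. C. Marques, \emph{Blow-up phenomena for the Yamabe equation II}, J. Differential Geom. 81 (2009).

\bibitem[CS]{CS} A. \v Cap, H. Schichl, \emph{Parabolic geometries and canonical Cartan connections}, Hokkaido Math. J. 29 (2000).

\bibitem[CM]{CM} H. Chen, L. Ma, \emph{Positive solutions of Yamabe-type equations with general potentials}, arXiv:2610.34417.

\bibitem[CWY]{CWY} W. Chen, J. Wei, S. Yan, \emph{Infinitely many solutions for the Schr\"odinger equations in $\R^N$ with critical growth}, J. Differential Equations 252 (2012).

\bibitem[CMY]{CMY} J.-H. Cheng, A. Malchiodi, P. Yang, \emph{On the Sobolev quotient of three-dimensional CR manifolds}, arXiv:1904.04665.

\bibitem[G]{G} N. Gamara, \emph{The CR Yamabe conjecture: the case $n=1$}, J. Eur. Math. Soc. 3 (2001).

\bibitem[GY]{GY} N. Gamara, R. Yacoub, \emph{CR Yamabe conjecture: the conformally flat case}, Pacific J. Math. 201 (2001).

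\bibitem[Gr]{Gr} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003).

\bibitem[JL1]{JL1} D. Jerison, J. M. Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. 25 (1987).

\bibitem[JL2]{JL2} D. Jerison, J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).

\bibitem[JL3]{JL3} D. Jerison, J. M. Lee, \emph{Intrinsic CR normal coordinates and the CR Yamabe problem}, J. Differential Geom. 29 (1989).

\bibitem[KMS]{KMS} M. Khuri, F. C. Marques, R. Schoen, \emph{A compactness theorem for the Yamabe problem}, J. Differential Geom. 81 (2009).

\bibitem[MU]{MU} A. Malchiodi, F. Uguzzoni, \emph{A perturbation result for the Webster scalar curvature problem on the CR sphere}, J. Math. Pures Appl. 81 (2002).

\bibitem[M1]{M1} Y. Matsumoto, \emph{Asymptotics of ACH-Einstein metrics}, J. Geom. Anal. 24 (2014).

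\bibitem[M2]{M2} Y. Matsumoto, \emph{GJMS operators, $Q$-curvature, and obstruction tensor of partially integrable CR manifolds}, arXiv:1402.4110.

\bibitem[Me]{Me} Y. Memarian, \emph{On Gromov's waist of the sphere theorem}, J. Topol. Anal. 3 (2011).

\bibitem[RS]{RS} L. P. Rothschild, E. M. Stein, \emph{Hypoelliptic differential operators and nilpotent groups}, Acta Math. 137 (1976).

\bibitem[St]{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).

\bibitem[T]{T} S. Tanno, \emph{Variational problems on contact Riemannian manifolds}, Trans. Amer. Math. Soc. 314 (1989).

\bibitem[VW]{VW} J. V\'etois, S. Wang, \emph{Infinitely many solutions for cubic nonlinear Schr\"odinger equations in dimension four}, Adv. Nonlinear Anal. 8 (2019).

\bibitem[WW]{WW} F. Wu, W. Wang, \emph{On the Yamabe problem on contact Riemannian manifolds}, arXiv:1501.06784.

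\bibitem[X1]{X1} \emph{Infinitely many positive solutions of a nonlinear Schr\"odinger equation without symmetry}, preprint, arXiv:2612.31024.

\bibitem[X2]{X2} \emph{Infinitely many positive solutions to the critical Neumann problem by minimax principle}, preprint, arXiv:2612.40187.

\end{thebibliography}

\end{document}
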